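# The critical Sobolev exponent for Kazhdan groups acting on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reznikov and Navas showed that Kazhdan groups of sufficiently smooth circle diffeomorphisms are finite. We determine the exact Sobolev regularity for which this holds. A Kazhdan group of bi-Lipschitz circle homeomorphisms that lies in $H^r$ for every $r<3/2$ is finite. For each fixed $r<3/2$, there is an infinite Kazhdan group of bi-Lipschitz circle homeomorphisms of class $H^r$. In particular, infinite Kazhdan groups of circle homeomorphisms exist. We also obtain nontrivial left-orderable Kazhdan groups.

## 1. Introduction

A *Kazhdan group* is a discrete group with property (T). All homeomorphisms preserve orientation. We write $S^1=\mathbb R/\mathbb Z$, with arc distance $d$.

### Previous results

Reznikov [R, Theorem II.1.7] proved that a group of $C^{1+\alpha}$ circle diffeomorphisms, $\alpha>1/2$, is not Kazhdan if it satisfies one of four additional hypotheses. Navas [N1] removed these hypotheses: every Kazhdan group of such diffeomorphisms is finite.

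Say that a group has *property $F_{L^p}$* if all its affine isometric actions on real $L^p$ spaces have fixed points. A Kazhdan group $G$ has $F_{L^p}$ for $1<p<2+\varepsilon(G)$; see [BFGM], where the range $p>2$ is credited to Fisher and Margulis. This extends the finiteness theorem to class $C^{3/2}$, and slightly below by an amount depending on $G$; see [BFGM, N2, N4]. Piecewise smooth homeomorphisms were treated by Lodha, Matte Bon and Triestino [LMT] and by Cornulier [Co].

In the other direction, it has been open whether any regularity is needed. Questions 2 and 3 of Navas's list [N4] ask whether there is an infinite Kazhdan group of homeomorphisms of the circle, or of the interval. The latter is the same as a nontrivial left-orderable Kazhdan group. Lattices in higher-rank simple Lie groups with finite centre are not examples [DH]. Duchesne [Du] constructed an uncountable, non-discrete topological group with property (T) acting on the circle.

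### New results

For $0<s<1$ and $1\le p<\infty$, let $\mathcal D^{s,p}$ be the set of bi-Lipschitz homeomorphisms $g$ of $S^1$ with $g'\in W^{s,p}$, that is,
$$[g']_{s,p}^p=\iint\frac{|g'(x)-g'(y)|^p}{d(x,y)^{1+sp}}\,dx\,dy=\int_{-1/2}^{1/2}\frac{\|g'(\cdot+h)-g'\|_p^p}{|h|^{1+sp}}\,dh<\infty .$$
By the chain rule and a change of variables, $\mathcal D^{s,p}$ is a group. The group $\mathcal D^{s,2}$ consists of the bi-Lipschitz homeomorphisms of class $H^{1+s}$.

**Theorem A.** *Let $G\le\mathrm{Homeo}_+(S^1)$ be a Kazhdan group. If $G\subset\mathcal D^{s,2}$ for every $s<1/2$, then $G$ is finite. More generally, $G$ is finite if, for some $1<p<\infty$, it has $F_{L^p}$ and lies in $\mathcal D^{s,p}$ for every $s<1/p$.*

The first hypothesis covers $C^{3/2}$ and piecewise $C^{3/2}$ diffeomorphisms. It also covers all bi-Lipschitz maps whose derivative has bounded quadratic variation. No continuity of the derivative is assumed. The second hypothesis covers $C^{1+1/p}$ diffeomorphisms.

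**Theorem B.** *Every countable subgroup of $\mathrm{Homeo}_+(S^1)$ is contained in an infinite simple Kazhdan group $\Gamma\le \mathrm{Homeo}_+(S^1)$ all of whose orbits are dense. Every countable left-orderable group embeds in a left-orderable Kazhdan group.*

This answers both questions above affirmatively. It also yields the sharpness of Theorem A.

**Theorem C.** *Let $1<p\le2$ and $0<s<1$. Then $\mathcal D^{s,p}$ contains an infinite Kazhdan group if and only if $sp<1$.*

These results do not decide whether there are infinite Kazhdan groups of $C^{1+\alpha}$ diffeomorphisms for $0\le\alpha<1/2$.

Theorem A is proved in §2, by placing the Reznikov–Navas cocycle in a weighted space. Theorem B is proved in §§3–5. It follows Shalom's scheme [Sh] of combining relative property (T) with bounded generation. Its main new ingredients are Lemmas 3.2 and 4.2. Theorem C is proved in §6.

We use the following standard facts. Kazhdan groups are finitely generated, have finite abelianization and have $F_{L^2}$; their finite-index subgroups are Kazhdan [BHV]. A countable group is left-orderable if and only if it embeds in $\mathrm{Homeo}_+(\mathbb R)$, and free groups are left-orderable [DNR]. Our commutator is $[x,y]=xyx^{-1}y^{-1}$. Supports are closed.

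## 2. Proof of Theorem A

The first lemma is a form of the robustness principle of Fisher and Margulis [FM].

**Lemma 2.1.** *Let $G$ have $F_{L^p}$ and a finite symmetric generating set $S$. There is $\varepsilon>0$ such that every affine action of $G$ on a real $L^p$ space, in which the elements of $S$ are $(1+\varepsilon)$-Lipschitz, has a fixed point.*

*Proof.* Suppose that for each $n$ there is an action without fixed points for $\varepsilon=1/n$. Put $D(v)=\max_{g\in S}\|gv-v\|$. There is $v_n$ such that $D\ge D(v_n)/2$ on the ball of radius $nD(v_n)$ about $v_n$. Otherwise, repeatedly halving $D$ would give a Cauchy sequence converging to a fixed point.

Take $v_n$ as origin and rescale so that $D(v_n)=1$. An ultraproduct of $L^p$ spaces is an $L^p$ space. The ultraproduct action is isometric and has $D\ge1/2$ everywhere, a contradiction. ∎

**Lemma 2.2.** *Let $G\le\mathrm{Homeo}_+(S^1)$ be an infinite Kazhdan group. There are a closed arc $I$ with $0<|I|<1$ and $f_0,f_1\in G$ such that $f_0I$ and $f_1I$ are disjoint subsets of $I$.*

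*Proof.* We use [N3, Proposition 3.12]: a finitely generated subgroup of $\mathrm{Homeo}_+(\mathbb R)$ with no nonzero invariant Radon measure contains *crossed* elements $f,g$. This means that $g$ maps a finite endpoint of some component $(u,v)$ of $\mathbb R\setminus\mathrm{Fix}(f)$ into $(u,v)$.

If $G$ preserves no probability measure, apply this to the group of all lifts of elements of $G$. Here $v-u\le1$, since $\mathrm{Fix}(f)$ is nonempty and periodic.

If $G$ preserves a probability measure, rotation number is a homomorphism. Its kernel $G_0$ has finite index and fixes the support of the measure pointwise. Let $J$ be a component of $S^1\setminus\mathrm{Fix}(G_0)$. If $G_0$ preserved a nonzero Radon measure on $J$, the associated translation number $G_0\to\mathbb R$ would vanish. Then $G_0$ would fix the support of that measure pointwise, which is impossible. So $G_0$ has crossed elements on $J$.

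In either case suppose, by symmetry, that $gu\in(u,v)$. Replacing $f$ by its inverse if necessary, assume that it moves points of $(u,v)$ towards $u$. Take $I=[u,w]$ with $gu<w<v$, and $f_0=f^n$, $f_1=gf^n$ with $n$ large. ∎

*Proof of Theorem A.* It suffices to prove the second statement. Suppose that $G$ is infinite. Take $S,\varepsilon,I,f_0,f_1$ from the lemmas. Write $K_g$ for the bi-Lipschitz constant of $g$, and put $K=\max(K_{f_0},K_{f_1})$. Choose $0<\eta<1$ such that
$$K^\eta<2,\qquad K_g^{\eta/p}\le1+\varepsilon\quad(g\in S).$$
Put $s=(1-\eta)/p$, so that $G\subset\mathcal D^{s,p}$.

**Step 1: an invariant measure on pairs.** Let $Y=\{(x,y)\in S^1\times S^1:x\ne y\}$ and $E=L^p(Y,d^\eta\,dx\,dy)$. The group $G$ acts on measurable functions on $Y$ by
$$\pi(g^{-1})v(x,y)=v(gx,gy)\,\big(g'(x)g'(y)\big)^{1/p}.$$
The norm of $\pi(g)$ on $E$ is at most $K_g^{\eta/p}$.

Let $k=d^{-2/p}$. We claim that $\pi(g^{-1})k-k\in E$. This function is bounded away from the diagonal. For $0<|h|<1/(2K_g)$, its value at $(x,x+h)$ is
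$$|h|^{-2/p}\left[\left(\frac{\sqrt{g'(x)g'(x+h)}}{\int_0^1g'(x+uh)\,du}\right)^{2/p}-1\right].$$
Since $K_g^{-1}\le g'\le K_g$, the bracket is bounded in absolute value by a constant times
$$|g'(x+h)-g'(x)|+\int_0^1|g'(x+uh)-g'(x)|\,du .$$
Put $\omega(h)=\|g'(\cdot+h)-g'\|_p$. The contribution of this region to the $p$-th power of the norm is at most a constant times
$$\int_{-1/2}^{1/2}\Big(\omega(h)^p+\int_0^1\omega(uh)^p\,du\Big)|h|^{\eta-2}\,dh\le2[g']_{s,p}^p .$$
This proves the claim.

Thus $v\mapsto\pi(g)(k+v)-k$ is an affine action on $E$. By Lemma 2.1 it has a fixed point $v$. The measure $m=|k+v|^p\,dx\,dy$ is $G$-invariant and finite on compact subsets of $Y$.

**Step 2: a second use of property (T).** Let $\delta=|I|$, and let $[x,y]$ denote the positively oriented arc from $x$ to $y$. Put
$$A=\{(x,y)\in Y:|[x,y]|<\delta\}.$$
By uniform continuity, $gA\triangle A$ is relatively compact in $Y$. Hence $g\mapsto1_{gA}-1_A$ is a cocycle in $L^2(m)$. By property (T) there is $C$ with $m(gA\triangle A)\le C$ for all $g$.

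For a binary word $w=w_1\cdots w_n$ put $f_w=f_{w_1}\cdots f_{w_n}$ and $I_w=f_wI$. If $[x,y]\supset I_w$, then $(x,y)\notin f_wA$. Therefore
$$m\{(x,y)\in A:[x,y]\supset I_w\}\le C\qquad\text{for all }w.\tag{1}$$

**Step 3: counting boxes.** Fix an integer $N>2^{p+4}C$. Put
$$r_n=\tfrac14\min\{\delta,\,d(f_0I,f_1I)\}\,K^{-n}.$$
The $2^n$ arcs $I_w$ with $|w|=n$ are at mutual distance at least $4r_n$. Each contains an arc $I_{ww'}$ of length less than $2^{-N}r_n$, because it contains arbitrarily many disjoint arcs of this form. Choose a point $b_w$ in that smaller arc. Consider the boxes
$$Q_{w,j}=(b_w-2r,\,b_w-r)\times(b_w+r,\,b_w+2r),\qquad r=2^{-j}r_n,\quad 1\le j\le N .$$
For fixed $n$ they are pairwise disjoint. On $Q_{w,j}$ we have $2r<d<4r$, so $\int_{Q_{w,j}}k^p\ge2^{-4}$.

By (1), applied to $ww'$, for each $w$ there is $j$ with
$$\int_{Q_{w,j}}|k+v|^p\le C/N\le2^{-p-4}.$$
The triangle inequality gives $\int_{Q_{w,j}}|v|^p\ge2^{-p-4}$ for this $j$. Summing over $w$,
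$$\|v\|_E^p\ \ge\ 2^n\,2^{-p-4}\,(2^{-N}r_n)^\eta .$$
The right side is a positive constant times $(2K^{-\eta})^n$, which tends to infinity. This contradicts $v\in E$. ∎

## 3. Two lemmas on relative property (T)

Let $G$ be a countable group. An *almost invariant sequence* consists of unitary representations $\pi_n$ of $G$ and unit vectors $\xi_n$ such that $\|\pi_n(g)\xi_n-\xi_n\|\to0$ for every $g\in G$. Call a subset *small in $G$* if, for every such sequence, the convergence is uniform on that subset. This is relative property (T) for subsets. We use the following elementary facts.

- Finite sets are small. So are subsets and finite products of small sets, and hence conjugates of a small set.
- A homomorphism $G\to G'$ sends sets small in $G$ to sets small in $G'$.
- A subgroup is small if and only if, for every almost invariant sequence, the distance from $\xi_n$ to the vectors fixed by that subgroup tends to $0$.
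- A group that is small in itself is Kazhdan.

The first lemma is essentially due to Kassabov [Ka], extending Shalom [Sh]. We include the proof because we need the acting group to be free.

**Lemma 3.1.** *Let $N$ be an abelian group with endomorphisms $\theta_0=\mathrm{id},\theta_1,\dots,\theta_r$. Suppose that $N$ is generated by the images of a finite set $N_0$ under words in the $\theta_i$. Let the free group $L'$ on $\lambda_i,\rho_i$ $(0\le i\le r)$ act on $M=N\oplus N$ by*
$$\lambda_i(x,y)=(x+\theta_iy,\,y),\qquad\rho_i(x,y)=(x,\,y+\theta_ix).$$
*Then $M\rtimes L'$ is finitely generated, and $M$ is small in it.*

*Proof.* We have $\lambda_i(0,x)-(0,x)=(\theta_ix,0)$, and symmetrically for $\rho_i$. So $L'$ and the elements $(x,0),(0,x)$ with $x\in N_0$ generate the group.

Take an almost invariant sequence. Let $\mu_n$ be the spectral measure of $\xi_n$ on $\widehat M=\widehat N\times\widehat N$, with characters valued in $\mathbb R/\mathbb Z$. We must show that $\mu_n(\widehat M\setminus\{0\})\to0$. Let $\mu$ be the setwise limit of the $\mu_n$ along an arbitrary free ultrafilter. It is a finitely additive probability measure on the Borel sets, and it suffices to prove $\mu(\widehat M\setminus\{0\})=0$.

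For $l\in L'$ and Borel $B$ we have $|\mu_n(lB)-\mu_n(B)|\le2\|\pi_n(l)\xi_n-\xi_n\|$. So $\mu$ is invariant under the dual maps
$$\lambda_i^*(\chi_1,\chi_2)=(\chi_1,\,\chi_2+\chi_1\theta_i),\qquad\rho_i^*(\chi_1,\chi_2)=(\chi_1+\chi_2\theta_i,\,\chi_2).$$

Fix $x\in N_0$ and push $\mu$ forward by $\chi\mapsto(\chi_1(x),\chi_2(x))$. By almost invariance under $(x,0)$ and $(0,x)$, the image gives full mass to every neighbourhood of $0$ in $(\mathbb R/\mathbb Z)^2$. It therefore lifts to a finitely additive measure on $\mathbb R^2$ with the same property. Invariance under $\lambda_0^*,\rho_0^*$ makes the lift $SL_2(\mathbb Z)$-invariant. If it gave positive mass to $\mathbb R^2\setminus\{0\}$, then projecting and integrating continuous functions would give an $SL_2(\mathbb Z)$-invariant probability measure on $\mathbb P^1(\mathbb R)$. There is no such measure. Hence, outside a $\mu$-null set, both $\chi_1$ and $\chi_2$ vanish on $N_0$.

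For $\chi\in\widehat N$, let $v(\chi)$ be the least length of a word $\theta$ in the $\theta_i$ such that $\chi\theta$ does not vanish on $N_0$. Put $v(0)=\infty$. If $v(\chi)\ne v(\chi')$, then $v(\chi+\chi')=\min\{v(\chi),v(\chi')\}$. If $1\le v(\chi)<\infty$, there is a least index $i(\chi)$ with $v(\chi\theta_{i(\chi)})<v(\chi)$.

Partition $\widehat M\setminus\{0\}$ into sets $A_<,A_=,A_>$ according as $v(\chi_1)$ is less than, equal to, or greater than $v(\chi_2)$. Off the null set above, the map $\chi\mapsto\lambda^*_{i(\chi_1)}\chi$ sends $A_<\cup A_=$ into $A_>$. It is injective because it preserves $\chi_1$, and it has finitely many measure-preserving pieces. This and the symmetric argument give
$$\mu(A_<)+\mu(A_=)\le\mu(A_>),\qquad\mu(A_>)+\mu(A_=)\le\mu(A_<).$$
So $\mu(A_=)=0$. Finally $\lambda_0^*A_<\subset A_=$ and $\rho_0^*A_>\subset A_=$, so all three sets are null. ∎

Now let $L$ be the free group on $a,b$. For $w\in L$, let $U_w$ be the set of reduced words beginning with $w$. Let $\mathcal B$ be the Boolean algebra of subsets of $L$ generated by the $U_w$. It is invariant under left translation, contains $\{1\}$, and
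$$L=U_a\sqcup aU_{a^{-1}}=U_b\sqcup bU_{b^{-1}}.\tag{2}$$

For a group $H$, let $H[\mathcal B]$ be the group of functions $L\to H$ with finitely many values and with level sets in $\mathcal B$. The group $L$ acts on it by $(l\cdot\varphi)(x)=\varphi(l^{-1}x)$. For $h\in H$ and $n\in\mathbb Z[\mathcal B]$, we write $h^n$ for the function $x\mapsto h^{n(x)}$.

Any two sets $U_w$ are nested or disjoint, so their indicators span $\mathbb Z[\mathcal B]$. Also $U_{wz}=wU_z$ whenever $z$ is a letter and $wz$ is reduced. Together with (2), this shows:
$$\mathbb Z[\mathcal B]\text{ is spanned by the translates of the }1_{U_z},\quad z\in\{a^{\pm1},b^{\pm1}\}.\tag{3}$$

In general, the group generated by finitely many small subgroups need not be small. For subgroups of the following form it is.

**Lemma 3.2.** *Let $\Theta:H[\mathcal B]\rtimes L\to G$ be a homomorphism of countable groups, and let $H_1,\dots,H_k\le H$. If each $\Theta(H_i[\mathcal B])$ is small in $G$, then so is $\Theta(\langle H_1,\dots,H_k\rangle[\mathcal B])$.*

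*Proof.* Let $\pi$ be the composition of $\Theta$ with a unitary representation of $G$, and let $\xi$ be a unit vector. For $U\in\mathcal B$, let $P_i^U$ be the orthogonal projection onto the vectors fixed by all elements of $H_i[\mathcal B]$ that are trivial outside $U$. Define the positive contraction
$$T_U=(P_k^U\cdots P_1^U)^*(P_k^U\cdots P_1^U).$$
If $U\cap V=\varnothing$, then $P_i^U$ commutes with every $P_j^V$, and $P_i^{U\cup V}=P_i^UP_i^V$. Hence
$$T_{U\sqcup V}=T_UT_V=T_VT_U.$$
Passing to common refinements, we see that all the $T_U$ commute. Moreover $\pi(l)T_U\pi(l)^{-1}=T_{lU}$ for $l\in L$.

Put $T=T_L$, and let $E_0,E,E_1$ be its spectral projections for $\{0\}$, $(0,1)$ and $\{1\}$. A vector fixed by $T$ is fixed successively by $P_1^L,\dots,P_k^L$. It is therefore fixed by $\langle H_1,\dots,H_k\rangle[\mathcal B]$, which is generated by the $H_i[\mathcal B]$. So it suffices to bound $E_0\xi$ and $E\xi$.

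Since $E_0T=0$,
$$\|E_0\xi\|\le\|\xi-T\xi\|\le2\sum_i\|\xi-P_i^L\xi\|.\tag{4}$$

Define a bounded Borel function by $\phi(x,y)=\log x/\log y$ if $0<y<1$ and $y\le x\le1$, and $\phi(x,y)=0$ otherwise. Using the joint functional calculus, put $D_U=\phi(T_U,T)$. Since $T=T_UT_{L\setminus U}$, the identities above give
$$0\le D_U\le1,\qquad D_L=E,\qquad D_{U\sqcup V}=D_U+D_V,\qquad\pi(l)D_U\pi(l)^{-1}=D_{lU}.$$
Thus $\mu(U)=\langle D_U\xi,\xi\rangle$ is a finitely additive positive measure on $\mathcal B$ of total mass $\|E\xi\|^2$. It satisfies $|\mu(lU)-\mu(U)|\le2\|\pi(l)\xi-\xi\|$. The four sets $U_{a^{\pm1}},U_{b^{\pm1}}$ are disjoint, so (2) gives
$$2\mu(L)\le\mu(L)+2\|\pi(a)\xi-\xi\|+2\|\pi(b)\xi-\xi\|.$$
That is,
$$\|E\xi\|^2\le2\|\pi(a)\xi-\xi\|+2\|\pi(b)\xi-\xi\|.\tag{5}$$

Along an almost invariant sequence for $G$, the right sides of (4) and (5) tend to $0$. Hence so does $\|\xi-E_1\xi\|$. ∎

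## 4. A group of interval homeomorphisms containing a small copy of itself

Let $\mathcal H=\mathrm{Homeo}_+[0,1]$, with elements extended by the identity to $\mathbb R$. The use of infinitely repeated homeomorphisms and commutators below is in the tradition of [NN, Ma]. Relations making a product of two commuting copies of an element conjugate to one copy also appear, in a different argument for property (T), in [SS].

A *pattern* is a countable family $\mathcal E=(e_x)$ of increasing embeddings $[0,1]\to(0,1)$ with the following property: the images lie in pairwise disjoint open intervals $O_x$, all contained in one compact subset of $(0,1)$.

For $h\in\mathcal H$, let $\Delta_{\mathcal E}(h)$ equal $e_xhe_x^{-1}$ on each $e_x[0,1]$, and the identity elsewhere. This is an increasing bijection, hence a homeomorphism, and $\Delta_{\mathcal E}$ is an endomorphism of $\mathcal H$. The composition $\Delta_{\mathcal E}\Delta_{\mathcal E'}$ is the endomorphism associated with the pattern $(e_xe'_y)$.

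**Lemma 4.1.** *There is a pattern, with endomorphism $\Delta$, such that for every pattern $\mathcal E$ there are $u,v\in\mathcal H$ with*
$$\Delta_{\mathcal E}(h)=u\Delta(h)u^{-1}\cdot v\Delta(h)^{-1}v^{-1}\qquad\text{for all }h\in\mathcal H.$$

*Proof.* The *gaps* of a Cantor set in $\mathbb R$ are the bounded components of its complement. Call a pattern *generic* if there is a Cantor set in $(0,1)$ such that:

- the images of the embeddings lie in distinct gaps;
- between any two gaps there are both an occupied gap and an empty gap.

Consider two generic patterns. The back-and-forth argument gives an order isomorphism between their sets of gaps that preserves occupancy. Realize it by increasing homeomorphisms between corresponding gaps that match the embeddings, and also match the two outer intervals. The result is an increasing bijection between dense subsets of $[0,1]$, so it extends to an element of $\mathcal H$. Hence the endomorphisms of any two generic patterns differ by an inner automorphism.

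It now suffices to find, for any $\mathcal E$, a pattern $\mathcal E'$ such that both $\mathcal E'$ and $\mathcal E\sqcup\mathcal E'$ are generic. Indeed, we then have $\Delta_{\mathcal E}(h)=\Delta_{\mathcal E\sqcup\mathcal E'}(h)\Delta_{\mathcal E'}(h)^{-1}$, and we can take $\Delta$ from any fixed generic pattern.

Choose open intervals $O'_x\supset e_x[0,1]$ with $\overline{O'_x}\subset O_x$. Choose $[\alpha,\beta]\subset(0,1)$ containing $\overline{\bigcup O_x}$ in its interior. In the closure of each component of $(\alpha,\beta)\setminus\overline{\bigcup O'_x}$, place an affine copy of the middle-thirds Cantor set with the same endpoints. Call the gaps of these copies *new*. Label a new gap even or odd according to the stage at which it is removed in the middle-thirds construction.

The new gaps and the $O'_x$ have dense union in $[\alpha,\beta]$. Their closures are pairwise disjoint and lie in $(\alpha,\beta)$. So they are exactly the gaps of a Cantor set. New gaps of both parities accumulate at each endpoint of each gap. For the gaps $O'_x$, this holds because $O_x\setminus\overline{O'_x}$ meets no $O'_y$. Let $\mathcal E'$ consist of one embedding into each even new gap. Then $\mathcal E'$ and $\mathcal E\sqcup\mathcal E'$ are generic. ∎

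**Lemma 4.2.** *Given a finite set $S\subset\mathcal H$ and finitely many patterns $\mathcal E_i$, there is a finitely generated group $H\le\mathcal H$ containing $S$ such that $\Delta_{\mathcal E_i}(H)\subset H$ for all $i$.*

*Proof.* Add to $S$ the elements $u,v$ of Lemma 4.1 for each $\mathcal E_i$ and for the pattern defining $\Delta^2$. Put $H=\langle S\cup\Delta(S)\rangle$. Lemma 4.1 gives $\Delta^2(S)\subset H$, and hence $\Delta(H)\subset H$. Applying it again gives $\Delta_{\mathcal E_i}(H)\subset H$. ∎

Let $\mathcal P$ be the group of homeomorphisms of $\mathbb R$ with finitely many dyadic breakpoints and with pieces $x\mapsto2^ix+q$, where $i\in\mathbb Z$ and $q\in\mathbb Z[1/2]$. We use two facts from [CFP]. Thompson's group $F=\mathcal P\cap\mathcal H$ is finitely generated. Any nondegenerate compact interval with dyadic endpoints can be mapped onto any other by an element of $\mathcal P$.

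The second fact lets us interpolate. In particular, if $f\in\mathcal P$, $K$ is a compact interval, and an open interval $J$ contains $K\cup fK$, then $f|_K$ extends to an element of $\mathcal P$ with compact support in $J$.

Put
$$c(x)=(x+1)/4,\qquad\iota(h)=chc^{-1}.$$
Thus $c\in\mathcal P$, and $\iota$ is the endomorphism of the one-element pattern $\{c|_{[0,1]}\}$.

**Proposition 4.3.** *For every countable set $Z\subset\mathcal H$ there is a finitely generated group $H\le\mathcal H$, containing $F$ and $\iota(Z)$, such that $\iota(H)\subset[H,H]$ and $\iota(H)$ is small in $H$.*

*Proof.* **Step 1: wreath products.** Let $O=(1/8,7/8)$. Choose $t\in\mathcal H$ that is the identity outside $O$, such that some open interval containing $c[0,1]$ has pairwise disjoint images under the $t^j$, $j\ge0$.

Any nontrivial free group $\Lambda$ of finite rank embeds in $\mathcal H$, supported in a compact subset of $(0,1)$, so that the intervals $lO$ $(l\in\Lambda)$ are pairwise disjoint. To see this, arrange intervals of summable lengths according to a left order on $\Lambda$. Let $\Lambda$ permute them affinely, extend by continuity, and change coordinates.

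Then $(lt^jc)_{l\in\Lambda,\,j\ge0}$ is a pattern. For any function $\varphi:\Lambda\to\mathcal H$, let $\Phi_\Lambda(\varphi)$ equal $(lt^jc)\,\varphi(l)\,(lt^jc)^{-1}$ on $lt^jc[0,1]$, and the identity elsewhere. Then $\Phi_\Lambda:\mathcal H^\Lambda\to\mathcal H$ is a homomorphism, and
$$l\,\Phi_\Lambda(\varphi)\,l^{-1}=\Phi_\Lambda(l\cdot\varphi),\qquad[\Phi_\Lambda(\varphi),t]=\iota(\varphi(1)).\tag{6}$$
The second identity holds because conjugation by $t$ removes precisely the copy with $l=1$ and $j=0$.

Apply this to $L=\langle a,b\rangle$, which we now regard as a subgroup of $\mathcal H$, and write $\Phi=\Phi_L$.

**Step 2: an auxiliary abelian group.** Let $N=\mathbb Z[\mathcal B]$, and let $\theta_1,\dots,\theta_4$ be the translations by $a^{\pm1},b^{\pm1}$. By (3), Lemma 3.1 applies and gives a group $M\rtimes L'$. Embed $L'$ in $\mathcal H$ as in Step 1.

Define a homomorphism $\psi:N\to\mathcal H$ by $\psi(n)=\Phi(a^n)$. For $m\in M$, define $\varphi_m:L'\to\mathcal H$ by
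$$\varphi_m(l)=\psi\big(\mathrm{pr}_1(l^{-1}m)\big).$$
The map $m\mapsto\varphi_m$ is an $L'$-equivariant homomorphism. By (6), the formulas $\Psi(m)=\Phi_{L'}(\varphi_m)$ and $\Psi(l)=l$ define a homomorphism $\Psi:M\rtimes L'\to\mathcal H$, and
$$[\Psi(n,0),t]=\iota(\Phi(a^n))\qquad(n\in N).\tag{7}$$

**Step 3: the group $H$.** Choose $\zeta:L\to\mathcal H$ whose image contains $Z$. By Lemma 4.2 there is a finitely generated group $H\le\mathcal H$ such that:

- $H$ contains $t$, $\Phi(\zeta)$, and the finitely generated groups $F$, $L$ and $\Psi(M\rtimes L')$;
- $H$ is mapped into itself by $\iota$ and by the four maps $h\mapsto\Phi(h^{1_{U_z}})$, $z\in\{a^{\pm1},b^{\pm1}\}$.

The last four maps are the endomorphisms of the patterns $(lt^jc)_{l\in U_z,\,j\ge0}$. All these data were fixed before $H$.

By (6), $\iota(\zeta(l))=[l^{-1}\Phi(\zeta)l,t]$, so $\iota(Z)\subset H$.

By (3), $H[\mathcal B]$ is generated by the translates of the functions $h^{1_{U_z}}$, $h\in H$. Hence $\Phi(H[\mathcal B])\subset H$. We obtain a homomorphism
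$$\Theta:H[\mathcal B]\rtimes L\to H,\qquad\Theta(\varphi\,l)=\iota(\Phi(\varphi)\,l).$$

**Step 4: smallness.** By Lemma 3.1, $\Psi(M)$ is small in $H$. By (7), so is $\Theta(\langle a\rangle[\mathcal B])$. Conjugating by a constant function, we see that $\Theta(\langle hah^{-1}\rangle[\mathcal B])$ is small in $H$ for each $h\in H$.

For $h\in H$, (6) gives
$$\iota(h)=\big[[\Phi(h^{1_{\{1\}}}),a],\,t\big].$$
So $\iota(H)$ lies in $[H,H]$ and in the normal closure of $a$ in $H$. Since $\iota(H)$ is finitely generated, it lies in a subgroup $H_*$ generated by finitely many $H$-conjugates of $a$. By Lemma 3.2, $\Theta(H_*[\mathcal B])$ is small in $H$.

By (6), $\iota^2(h)=[\Theta(h^{1_L}),\iota(t)]$. Therefore $\iota^2(H_*)$ is small in $H$, and so is its subgroup $\iota^3(H)$. Finally, choose $f\in F$ with $fc^3=c$ on $[0,1]$. Then $\iota(H)=f\iota^3(H)f^{-1}$ is small in $H$. ∎

## 5. Proof of Theorem B

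Let $H$ be given by Proposition 4.3. The set $Z$ will be specified at the end. Form the increasing union
$$G=\bigcup_{n\ge0}c^{-n}Hc^n.$$
This is a countable group of compactly supported homeomorphisms of $\mathbb R$, and it contains $Z$. The intervals $c^{-n}[0,1]$ exhaust $\mathbb R$, so $G$ contains all compactly supported elements of $\mathcal P$. By interpolation, $\mathcal P$ normalizes $G$.

For a bounded open interval $J$, let $G_J$ be the group of elements of $G$ with support in $J$.

**Lemma 5.1.** *If $\overline J\subset J'$, then $G_J$ is small in $G_{J'}$ and is contained in $[G_{J'},G_{J'}]$.*

*Proof.* We first show that $G_{(0,1)}\subset H$. Given $g\in G_{(0,1)}$, choose $n$ with $c^ngc^{-n}\in H$. Choose $f\in F$ agreeing with $c^n$ on the support of $g$. Then $fgf^{-1}=c^ngc^{-n}$, so $g\in H$.

Now choose $\sigma\in\mathcal P$ with $J\subset\sigma c\big((0,1)\big)$ and $\sigma[0,1]\subset J'$. Then
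$$G_J\subset\sigma\,\iota(H)\,\sigma^{-1}\subset\sigma H\sigma^{-1}\subset G_{J'},$$
and both assertions follow from Proposition 4.3. ∎

Let $\tau(x)=x+1$. For a homeomorphism $g$ supported in an open interval of length at most $1$, put
$$\mathrm{per}(g)=\prod_{k\in\mathbb Z}\tau^kg\tau^{-k}.$$
On each $G_J$ with $|J|\le1$, this is an injective homomorphism. Let $\widetilde\Gamma$ be the group generated by all these groups $\mathrm{per}(G_J)$. It is countable and commutes with $\tau$. By Lemma 5.1 it is perfect.

The group $\widetilde\Gamma$ contains all dyadic translations. Indeed, let $\rho$ be a dyadic translation by at most $1/4$. Choose $f\in\mathcal P$, supported in $(0,1)$, that agrees with $\rho$ near $1/2$. Then $\mathrm{per}(f)^{-1}\rho=\mathrm{per}(f_1)$ for some $f_1\in\mathcal P$ supported in $(1/2,3/2)$.

Define
$$\Gamma=\widetilde\Gamma/\langle\tau\rangle\le\mathrm{Homeo}_+(S^1).$$
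It contains the dyadic rotations, so it is infinite and all its orbits are dense. Let $\Gamma_J$ be the image of $\mathrm{per}(G_J)$ in $\Gamma$. By Lemma 5.1,
$$\Gamma_J\text{ is small in }\Gamma\text{ whenever }|J|<1.\tag{8}$$

**Lemma 5.2.** *Let $\gamma\in\widetilde\Gamma$.*

1. *On any compact interval, $\gamma$ agrees with an element of $G$.*
2. *If $\gamma$ is the identity on $[0,1/2]$, then $\gamma=\mathrm{per}(\gamma_0)$ for some $\gamma_0\in G$ supported in $[1/2,1]$.*

*Proof.* Write $\gamma=\mathrm{per}(g_1)\cdots\mathrm{per}(g_n)$. For integers $i\le j$, define $\gamma_{i,j}\in G$ by replacing each factor $\mathrm{per}(g_r)$ by $\prod_{k=i}^j\tau^kg_r\tau^{-k}$. Every factor moves points by less than $1$. So there is $R$ such that, for each $x$, the value $\gamma_{i,j}(x)$ depends only on $[i,j]\cap[x-R,x+R]$, and equals $\gamma(x)$ if $[i,j]\supset[x-R,x+R]$. This proves (1).

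For (2), let $\gamma_0$ equal $\gamma$ on $[1/2,1]$ and the identity elsewhere. We must show that $\gamma_0\in G$. Put $u=\gamma_{-m,m}$ and $w=\gamma_{-m,m+1}$, and note that $\tau u\tau^{-1}=\gamma_{-m+1,m+1}$. For large $m$,
$$w=u\ \text{ on }(-\infty,0],\qquad w=u=\gamma\ \text{ on }[0,3/2],\qquad w=\tau u\tau^{-1}\ \text{ on }[3/2,\infty).$$
Choose $\sigma\in\mathcal P$ equal to the identity on $(-\infty,0]$ and to $\tau$ on $[1/2,\infty)$. Since $u$ is the identity on $[0,1/2]$, the map $\sigma u\sigma^{-1}$ is the identity on $[0,3/2]$ and agrees with $w$ elsewhere. Hence $w=\gamma_0\,\sigma u\sigma^{-1}$, and $\gamma_0\in G$. ∎

**Property (T).** Put $J_1=(-1/16,13/16)$ and $J_2=(3/8,9/8)$. Let $\gamma\in\widetilde\Gamma$. One of $\gamma[0,1/2]$ and $\gamma[1/2,1]$ has length at most $1/2$. So, after composing on both sides with translations by multiples of $1/4$, we may assume that $\gamma[0,1/2]\subset[0,3/4]$.

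By Lemma 5.2(1), some $g\in G$ agrees with $\gamma$ on $[0,1/2]$. Conjugate $g$ by an element of $\mathcal P$ that is the identity on $[0,3/4]$ and maps the support of $g$ into $J_1$. We may thus assume that $g\in G_{J_1}$. By Lemma 5.2(2), $\mathrm{per}(g)^{-1}\gamma\in\mathrm{per}(G_{J_2})$. Hence
$$\Gamma=C_4\,\Gamma_{J_1}\,\Gamma_{J_2}\,C_4,$$
where $C_4$ is the rotation group of order four. By (8), $\Gamma$ is small in itself, so it is Kazhdan.

A perfect central extension of a Kazhdan group is Kazhdan, by a theorem of Serre [BHV, Theorem 1.7.11]. So the left-orderable group $\widetilde\Gamma\le\mathrm{Homeo}_+(\mathbb R)$ is Kazhdan too.

**Simplicity.** Let $n\ne1$ belong to a normal subgroup of $\Gamma$. Choose a short interval $J'$ whose image in $S^1$ is disjoint from its translate by $n$. For $x,y\in\Gamma_{J'}$ we have $[x,y]=[[x,n],y]$. By Lemma 5.1, the normal subgroup contains $\Gamma_J$ whenever $\overline J\subset J'$. Every defining generator of $\Gamma$ can be conjugated into $\Gamma_J$: first shrink its support using some $\mathrm{per}(f)$ with $f\in\mathcal P$, then apply a dyadic rotation. So $\Gamma$ is simple.

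**The embeddings.** Every circle homeomorphism is a finite product of homeomorphisms supported in proper closed arcs. Each such factor is conjugate, by a dyadic rotation, to the projection of $\mathrm{per}(z)$ for some $z$ supported in $(0,1)$. Given a countable subgroup of $\mathrm{Homeo}_+(S^1)$, choose one such factorization for each element, and let $Z$ consist of the resulting maps $z$. Then $\Gamma$ contains the given subgroup.

A countable left-orderable group is isomorphic to a group $Z$ of homeomorphisms supported in $[1/4,1/2]$. For this choice of $Z$, the map $\mathrm{per}$ embeds it in $\widetilde\Gamma$. ∎

## 6. Proof of Theorem C

Deroin, Kleptsyn and Navas [DKN] showed that every countable group of circle homeomorphisms is conjugate to a bi-Lipschitz group. We refine the weighted-orbit proof of this fact [N4, Example 1] by starting from a measure on a very thin Cantor set.

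**Proposition 6.1.** *Let $G\le\mathrm{Homeo}_+(S^1)$ be finitely generated, with all orbits dense. If $p\ge1$ and $0<s<1/p$, then $G$ is topologically conjugate to a subgroup of $\mathcal D^{s,p}$.*

*Proof.* Let $S$ be a finite symmetric generating set containing $1$. Put $q=|S|$, and write $|g|$ for word length.

Call $x$ *regular* if it lies in none of the sets $\partial\,\mathrm{Fix}(g)$, $g\in G$. By Baire's theorem, every open arc contains uncountably many regular points. Two elements of $G$ that agree at a regular point agree near it.

We construct families $\mathcal C_n$ of $2^n$ disjoint nondegenerate closed arcs, with lengths tending to $0$, each containing two arcs of $\mathcal C_{n+1}$. We require that, for $g,h\in S^n$ and $J,J'\in\mathcal C_n$,
$$gJ\cap hJ'\ne\varnothing\quad\Longrightarrow\quad J=J'\text{ and }g|_J=h|_J.\tag{9}$$
Start with any arc. Given $\mathcal C_{n-1}$, choose two regular points in the interior of each of its arcs, with all $2^n$ points in distinct orbits. Sufficiently short arcs around these points satisfy (9).

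Let $\kappa$ be the nonatomic probability measure giving mass $2^{-n}$ to each arc of $\mathcal C_n$. For $0<\theta\le1/(2q)$ put
$$\nu=\sum_{g\in G}\theta^{|g|}g_*\kappa,\qquad\nu_n=\sum_{|g|\le n}\theta^{|g|}g_*\kappa .$$
Then $\nu$ is finite and nonatomic, and $\|\nu-\nu_n\|\le(q\theta)^n$. It has full support because orbits are dense. For $u\in S$,
$$\theta\nu\le u_*\nu\le\theta^{-1}\nu,\qquad u_*\nu_{n-1}\le\theta^{-1}\nu_n .$$
Fix $u\in S$, and let $\rho=d(u_*\nu)/d\nu$.

There are at most $(2q)^n$ arcs $gJ$ with $g\in S^n$ and $J\in\mathcal C_n$. By (9), any two are equal or disjoint. On each $gJ$, both $\nu_n$ and $u_*\nu_{n-1}$ are multiples of $g_*(\kappa|_J)$, and both measures vanish off these arcs. Hence $u_*\nu_{n-1}=\rho_n\nu_n$, where $\rho_n$ is a step function with values in $[0,\theta^{-1}]$ and at most $2(2q)^n$ jumps. Moreover
$$\|\rho-\rho_n\|_{L^1(\nu)}\le\|\nu-\nu_{n-1}\|+\theta^{-1}\|\nu-\nu_n\|\le C(q\theta)^n .$$
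Here and below, constants do not depend on $n$ or $h$.

Conjugate the action so that $\nu$ becomes a multiple of Lebesgue measure. Then $u^{-1}$ is bi-Lipschitz with derivative $\rho$. Comparison with $\rho_n$ gives
$$\|\rho(\cdot+h)-\rho\|_1\le C'\big((q\theta)^n+(2q)^n|h|\big)\qquad(n\ge1).$$
For $0<|h|\le1/2$, choose $n$ with $(\theta/2)^n\le|h|<(\theta/2)^{n-1}$. Since $\rho$ is bounded, we obtain
$$\|\rho(\cdot+h)-\rho\|_p^p\le C''|h|^\beta,\qquad\beta=\frac{\log(q\theta)}{\log(\theta/2)}.$$
As $\theta\to0$ we have $\beta\to1$. Choose $\theta$ so that $\beta>sp$. Then every generator lies in the group $\mathcal D^{s,p}$. ∎

*Proof of Theorem C.* If $sp<1$, apply Proposition 6.1 to a group $\Gamma$ from Theorem B.

Suppose that $sp\ge1$ and $p\le2$. Since the derivatives are bounded, $\mathcal D^{s,p}\subset\mathcal D^{sp/2,\,2}$, and the latter group lies in $\mathcal D^{s',2}$ for every $s'<1/2$. By Theorem A, every Kazhdan subgroup of $\mathcal D^{s,p}$ is finite. ∎

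## References

[BFGM] U. Bader, A. Furman, T. Gelander, N. Monod, *Property (T) and rigidity for actions on Banach spaces*, Acta Math. 198 (2007).

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[CFP] J. Cannon, W. Floyd, W. Parry, *Introductory notes on Richard Thompson's groups*, Enseign. Math. 42 (1996).

[Co] Y. Cornulier, *Commensurating actions for groups of piecewise continuous transformations*, arXiv preprint, 2018.

[DH] B. Deroin, S. Hurtado, *Non left-orderability of lattices in higher rank semi-simple Lie groups*, arXiv preprint, 2020.

[DKN] B. Deroin, V. Kleptsyn, A. Navas, *Sur la dynamique unidimensionnelle en régularité intermédiaire*, Acta Math. 199 (2007).

[DNR] B. Deroin, A. Navas, C. Rivas, *Groups, Orders, and Dynamics*, arXiv:1408.5805.

[Du] B. Duchesne, *A group with Property (T) acting on the circle*, arXiv:2011.12861.

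[FM] D. Fisher, G. Margulis, *Almost isometric actions, property (T), and local rigidity*, Invent. Math. 162 (2005).

[Ka] M. Kassabov, *Universal lattices and unbounded rank expanders*, Invent. Math. 170 (2007).

[LMT] Y. Lodha, N. Matte Bon, M. Triestino, *Property FW, differentiable structures, and smoothability of singular actions*, arXiv:1803.08567.

[Ma] J. Mather, *The vanishing of the homology of certain groups of homeomorphisms*, Topology 10 (1971).

[N1] A. Navas, *Actions de groupes de Kazhdan sur le cercle*, Ann. Sci. École Norm. Sup. 35 (2002).

[N2] A. Navas, *Reduction of cocycles and groups of diffeomorphisms of the circle*, arXiv:math/0508640.

[N3] A. Navas, *On the dynamics of (left) orderable groups*, Ann. Inst. Fourier 60 (2010); numbering as in arXiv:0710.2466.

[N4] A. Navas, *Group actions on 1-manifolds: a list of very concrete open questions*, Proc. ICM 2018; arXiv:1712.06462.

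[NN] B. H. Neumann, H. Neumann, *Embedding theorems for groups*, J. London Math. Soc. 34 (1959).

[R] A. Reznikov, *Analytic topology of groups, actions, strings and varietes*, arXiv preprint, January 2000.

[SS] R. Sauer, E. Schesler, *Higher Brin–Thompson groups are Kazhdan*, with an appendix by F. Fournier-Facio, arXiv:2610.09524.

[Sh] Y. Shalom, *Bounded generation and Kazhdan's property (T)*, Publ. Math. IHÉS 90 (1999).
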